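# Inhomogeneous solutions of the string equations with constant dilaton and parallel spinors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact simply connected manifolds carrying a Ricci flat metric connection with closed, non-zero skew-symmetric torsion and parallel spinors. One family is hermitian and irreducible, and realizes every cohomogeneity. In a second family the dimension is unbounded while the isometry group has dimension 15. In dimension 7 we obtain incomplete cocalibrated $G_2$-manifolds whose characteristic connection is Ricci flat, has non-zero torsion and has holonomy exactly $G_2$.

*Subj. Class.:* Connections with torsion, Spin geometry, String theory

## 1. Introduction

A background for the common sector of type II string theory consists of a Riemannian metric $g$, a closed 3-form $T$ and a dilaton function. Let $\nabla=\nabla^g+\frac12T$ be the metric connection with torsion $T$. For constant dilaton the field equations are
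$$\mathrm{Ric}^\nabla=0,\qquad dT=0. \tag{1}$$
Equivalently, $T$ is harmonic and $\mathrm{Ric}^g_{ij}=\frac14T_{imn}T_{jmn}$. We call such a triple $(M,g,T)$ a *solution*. The term *Bismut Ricci flat* is also in use. The system is overdetermined, since the contracted Bianchi identity forces $|T|$ to be constant.

Friedrich and Ivanov [FI] looked for solutions admitting a $\nabla$-parallel spinor $\Psi$. The second Killing spinor equation $T\cdot\Psi=0$ has to be dropped in this problem, because Corollary 3.2 of [FI] gives $T\cdot T\cdot\Psi=|T|^2\Psi$. For cocalibrated $G_2$-structures they reduced (1) to one non-linear equation and left its solvability open [FI, Remark 5.5].

To our knowledge, every compact solution found so far is locally the product of a Ricci flat manifold and a homogeneous space. Non-flat homogeneous solutions go back to [GMM] and were constructed systematically by Podestà and Raffero [PR1, PR2] and by Lauret and Will [LW].

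In hermitian geometry, pluriclosed metrics with vanishing Bismut Ricci form are called Bismut Hermitian–Einstein. On a compact manifold they solve the string equations for some dilaton. Apostolov, Barbaro, Lee and Streets [ABLS] proved a rigidity theorem for threefolds on which this dilaton is constant. Inhomogeneous threefolds, for which the dilaton is allowed to vary, were found in [ALL, PR3].

In dimension 7, Friedrich [F] described the solutions with a maximal number of parallel vector fields. The only cocalibrated examples with $T\ne0$ recorded by Fino and Fowdar [FF1] are the products of $S^3$ with a hyperkähler 4-manifold. Their recent complete examples [FF2] have $\mathrm{Ric}^\nabla\neq0$.

We show that a constant dilaton forces neither homogeneity nor a splitting, even in the presence of parallel spinors.

a) In every complex dimension $m\ge4$ there is a compact, simply connected, irreducible, non-Kähler hermitian solution with holonomy in $SU(m)$ and cohomogeneity $m-4$. For each $m\geq5$ infinitely many homotopy types occur (Theorem 4.1).

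b) There are compact simply connected solutions with parallel spinors, of arbitrarily large dimension, whose isometry group has dimension 15 (Theorem 5.1).

c) The equation of [FI, Remark 5.5] has solutions with $T\neq0$ and holonomy exactly $G_2$ (Theorem 6.3).

The metrics in c) are incomplete. We do not decide whether a compact 7-dimensional solution with $T\ne 0$ and a parallel spinor must be locally a product.

The manifolds in a) and b) are two-sided quotients of compact Lie groups. Their metric and 3-form are those of the asymmetrically gauged Wess–Zumino–Witten model [W, QS], or of Courant reduction [BCG, C, Wa]. Chains of such models coupled through their currents also appear in [GS]. In general these quotients have a non-constant dilaton, the logarithm of a determinant. Our main observation is that a triangularity condition makes every operator $X\mapsto R^\nabla(X,Y)Z$ nilpotent, and that this condition is compatible with parallel spinors and with very little symmetry. For c) we deform the semi-flat $G_2$-metrics of Baraglia [Ba].

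## 2. The curvature of two-sided quotients

The geometry in this section is known, and we derive the formulas that we need. We write $R(X,Y,Z,V)=g(R(X,Y)Z,V)$ and $\mathrm{Ric}(Y,Z)=\mathrm{tr}(X\mapsto R(X,Y)Z)$. For any 3-form $T$ the connections $\nabla=\nabla^g+\frac12T$ and $\nabla'=\nabla^g-\frac12T$ satisfy the standard identity
$$R^\nabla(X,Y,Z,V)-R^{\nabla'}(Z,V,X,Y)=\tfrac12\,dT(X,Y,Z,V). \tag{2}$$

Let $G$ and $K$ be compact connected Lie groups with bi-invariant metrics $\langle\,,\rangle$. Let $l,r:K\to G$ be homomorphisms whose differentials $l,r:\mathfrak k\to\mathfrak g$ are **both isometric**. Suppose that the action
$$k\cdot h=l(k)\,h\,r(k)^{-1}$$
of $K$ on $G$ is free, and denote the quotient by $M$. If $G$ is simply connected, so is $M$. Put
$$\mathfrak m=l(\mathfrak k)^\perp,\qquad \mathfrak m'=r(\mathfrak k)^\perp,\qquad B=r^*\mathrm{Ad}_h^{-1}\,l\in\mathrm{End}(\mathfrak k),$$
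where the star denotes the adjoint.

We write $x^R,x^L$ for the right- and left-invariant fields defined by $x\in\mathfrak g$, and $\rho,\lambda$ for the right and left Maurer–Cartan forms. The fundamental field of $\xi\in\mathfrak k$ is $\xi_G=(l\xi)^R-(r\xi)^L$, and
$$l^*\rho(\xi_G)=(1-B^*)\xi,\qquad r^*\lambda(\xi_G)=-(1-B)\xi. \tag{3}$$
If $B\xi=\xi$, comparison of lengths gives $\mathrm{Ad}_h^{-1}l\xi=r\xi$. Then $\xi_G(h)=0$, so $\xi=0$. Hence $1-B$ is invertible, and we set
$$\Phi=l\,(1-B)^{-1}r^*\in\mathrm{End}(\mathfrak g).$$

By (3), the $K$-invariant distributions $\mathfrak m^R$ and $(\mathfrak m')^L$ are principal connections on $G\to M$. Let $\hat X$ and $\hat X'$ be the corresponding lifts of a vector field $X$. Then $X$ is represented by either of the functions
$$x=\rho(\hat X):G\to\mathfrak m,\qquad x'=\lambda(\hat X'):G\to\mathfrak m',$$
which are equivariant for $\mathrm{Ad}\circ l$ and $\mathrm{Ad}\circ r$ respectively. Writing $\hat X-\hat X'=\xi_G$ at a point gives
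$$x-l\xi=\mathrm{Ad}_h(x'-r\xi).$$
On each side the two summands are orthogonal, so $|x|=|x'|$. We define the metric of $M$ by
$$g(X,Y)=\langle x,y\rangle=\langle x',y'\rangle .$$
Applying $r^*\mathrm{Ad}_h^{-1}$ to the same equation gives $l\xi=-\Phi\,\mathrm{Ad}_h^{-1}x$. Therefore
$$x'\equiv Sx \pmod{r(\mathfrak k)},\qquad S=\mathrm{Ad}_h^{-1}(1+\Phi\,\mathrm{Ad}_h^{-1}). \tag{4}$$

Let $\nabla_XY$ be the vector field represented by $\hat X'(y):G\to\mathfrak m$, and let $\nabla'_XY$ be the one represented by $\hat X(y'):G\to\mathfrak m'$. These are metric connections.

**Proposition 2.1.** *The torsion $T$ of $\nabla$ is a closed 3-form, and $\nabla'$ has torsion $-T$. The field $R^\nabla(X,Y)Z$ is represented by $-[\Phi[x',y'],z]$, so that*
$$R^\nabla(X,Y,Z,V)=-\langle\Phi[x',y'],[z,v]\rangle. \tag{5}$$

**Proof.** Left- and right-invariant fields commute, so
$$[\hat X',\hat Y]=(\hat X'y)^R-(\hat Yx')^L.$$
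On $M$ this reads $[X,Y]=\nabla_XY-\nabla'_YX$. Hence $T(Y,X)=\nabla_YX-\nabla'_YX$. The difference of two metric connections is skew-adjoint in $X$. Thus $T$ is a 3-form and $\nabla'=\nabla^g-\frac12T$.

Write $[\hat X',\hat Y']-\widehat{[X,Y]}{}'=\xi_G$ at a point. Applying $r^*\lambda$ and using (3) gives $r^*[x',y']=-(1-B)\xi$. Since $\xi_G(z)=[l\xi,z]$, we obtain (5).

Similarly, if $[\hat Z,\hat V]-\widehat{[Z,V]}=\zeta_G$, then $-l^*[z,v]=(1-B^*)\zeta$, and
$$R^{\nabla'}(Z,V,X,Y)=-\langle(1-B^*)^{-1}l^*[z,v],\,r^*[x',y']\rangle.$$
This equals (5). By (2), $dT=0$. $\square$

**Proposition 2.2.** *If $\mathfrak m'$ generates the Lie algebra $\mathfrak g$, the holonomy group of $\nabla$ is $\mathrm{Ad}\,l(K)$ acting on $\mathfrak m$. If $\mathfrak m$ generates $\mathfrak g$, the holonomy group of $\nabla'$ is $\mathrm{Ad}\,r(K)$ acting on $\mathfrak m'$.*

**Proof.** The connection $\nabla$ on $TM=G\times_K\mathfrak m$ is associated with the principal connection $(\mathfrak m')^L$. If this distribution is bracket generating, Chow's theorem joins any two points of $G$ by a horizontal path. Its holonomy group is then $K$. The second statement is proved in the same way. $\square$

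## 3. The $\nabla$-Ricci tensor of a triangular quotient

We call the quotient **triangular** if there is a decomposition $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$ into non-zero ideals such that $L=l\,r^*$ satisfies
$$L(\mathfrak g_\alpha)\subset\mathfrak g_{\alpha+1}\oplus\dots\oplus\mathfrak g_s\qquad\text{for all }\alpha .$$

**Theorem 3.1.** *On a triangular quotient the endomorphism $X\mapsto R^\nabla(X,Y)Z$ is nilpotent for all $Y,Z$. In particular $(M,g,T)$ is a solution of* (1).

**Proof.** Consider the decreasing filtration $F_\alpha=\mathfrak g_\alpha\oplus\dots\oplus\mathfrak g_s$. It is preserved by $\mathrm{Ad}_h$ and by every inner derivation, and $L(F_\alpha)\subset F_{\alpha+1}$. Since $lB^jr^*=(L\,\mathrm{Ad}_h^{-1})^jL$, the operator $B$ is nilpotent and
$$\Phi=\sum_{j\ge0}(L\,\mathrm{Ad}_h^{-1})^jL. \tag{6}$$
Thus $\Phi(F_\alpha)\subset F_{\alpha+1}$ and $S(F_\alpha)\subset F_\alpha$.

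We have $[r(\mathfrak k),y']\subset\mathfrak m'=\ker\Phi$. By (4) we may therefore replace $x'$ by $Sx$ in Proposition 2.1. It follows that $X\mapsto R^\nabla(X,Y)Z$ is the restriction to $\mathfrak m$ of
$$-\,\mathrm{ad}_z\circ\Phi\circ\mathrm{ad}_{y'}\circ S .$$
This endomorphism of $\mathfrak g$ maps $F_\alpha$ into $F_{\alpha+1}$, so it is nilpotent. $\square$

For $s=2$ the group $K$ acts on one factor from the right and on the other from the left. This gives homogeneous solutions of the type studied in [GMM, PR1, PR2, LW]. For $s\ge3$ it can act on the middle factors from both sides. We detect the resulting loss of symmetry with the following lemma, in which $\mathrm{Iso}_0$ is the identity component of the isometry group.

**Lemma 3.2.** *On a compact solution, $\mathrm{Iso}_0$ preserves $T$, $\nabla$ and $\nabla'$. It preserves each subbundle of $TM$ defined by an isotypic component of the holonomy representation of $\nabla$ or of $\nabla'$.*

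**Proof.** A connected group of isometries fixes every harmonic form. It therefore preserves both connections and permutes the finitely many subbundles in question. Being connected, it fixes each of them. $\square$

## 4. Hermitian solutions of arbitrary cohomogeneity

**Theorem 4.1.** *For every $m\ge4$ there is a compact simply connected hermitian manifold $(M^{2m},g,J)$ whose hermitian connection $\nabla$ with skew-symmetric torsion $T$ has the following properties.*

1) *$\mathrm{Ric}^\nabla=0$, $dT=0$ and $T\neq0$.*

2) *The holonomy group of $\nabla$ is the maximal torus of $SU(m-2)\subset SU(m)$. In particular there are $\nabla$-parallel spinors.*

3) *The isometry group of $g$ acts with cohomogeneity $m-4$.*

4) *$(M,g)$ is not a Riemannian product.*

*For each $m\ge5$ these manifolds realize infinitely many homotopy types.*

**Proof.** Put $b=m-3$ and $s=b+2$.

*The weights.* We need positive numbers $\kappa_1,\dots,\kappa_s$ and vectors $v_1,\dots,v_b\in\mathbb Z^s$ such that
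$$v_{j\alpha}\neq0\iff\alpha>j,\qquad \sum_\alpha v_{j\alpha}=0,\qquad \sum_\alpha\kappa_\alpha v_{i\alpha}v_{j\alpha}=\kappa_j\delta_{ij}. \tag{7}$$
Start with $\kappa_{s-1}=\kappa_s=1$. For $j=b,b-1,\dots,1$ define
$$c_j=\Big(\sum_{\alpha>j+1}\kappa_\alpha^{-1}\Big)^{-1},\qquad v_j=d_j\Big(e_{j+1}-c_j\sum_{\alpha>j+1}\kappa_\alpha^{-1}e_\alpha\Big),\qquad \kappa_j=\sum_{\alpha>j}\kappa_\alpha v_{j\alpha}^2,$$
where $d_j$ is any positive integer that clears the denominators. For $i>j$ the vector $v_i$ is supported in $\alpha>j+1$, so
$$\sum_\alpha\kappa_\alpha v_{i\alpha}v_{j\alpha}=-d_jc_j\sum_\alpha v_{i\alpha}=0.$$
The other conditions in (7) hold by definition.

*The quotient.* Let $G=Sp(1)^s$, with metric $\kappa_\alpha|\cdot|^2$ on $\mathfrak g_\alpha=\mathrm{Im}\,\mathbb H$. Let $K=\mathbb R^b/2\pi\mathbb Z^b$, with metric $\sum\kappa_jdt_j^2$. Put $l_\alpha=\sum_jv_{j\alpha}t_j$ and
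$$l(t)=(e^{\mathbf il_1},\dots,e^{\mathbf il_s}),\qquad r(t)=(e^{\mathbf it_1},\dots,e^{\mathbf it_b},1,1).$$
Both differentials are isometric by (7).

The form $l_\alpha$ involves only the $t_j$ with $j<\alpha$. If $t$ fixes a point of $G$, we therefore find successively $e^{\mathbf it_1}=1,\dots,e^{\mathbf it_b}=1$. So the action is free.

The map $r^*$ sends $\mathfrak g_j$ to $\mathbb R\partial_j$ for $j\le b$ and vanishes on the last two factors. So the quotient is triangular. By Theorem 3.1 it is a simply connected solution of dimension $3s-b=2m$.

*Holonomy and complex structure.* Write $\mathfrak g_\alpha=\mathbb R\mathbf i_\alpha\oplus P_\alpha$, where $P_\alpha=\mathrm{span}(\mathbf j,\mathbf k)$. We have $l_1=0$. The forms $l_2,\dots,l_s$ span $\mathfrak k^*$, and their only linear relation is $\sum l_\alpha=0$. With $\mathfrak a=\mathrm{span}\big(\mathbf i_1,\sum_{\alpha\ge2}\mathbf i_\alpha/\kappa_\alpha\big)$ we get
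$$\mathfrak m=\mathfrak a\oplus P_1\oplus\dots\oplus P_s,\qquad \mathfrak m'=P_1\oplus\dots\oplus P_b\oplus\mathfrak g_{s-1}\oplus\mathfrak g_s .$$
Both spaces generate $\mathfrak g$. The group $K$ acts on $P_\alpha\subset\mathfrak m$ by $e^{2\mathbf il_\alpha}$ and on $P_j\subset\mathfrak m'$ by $e^{2\mathbf it_j}$.

Define $J$ on $\mathfrak m$ as left multiplication by $\mathbf i$ on each $P_\alpha$ and as a rotation through $\pi/2$ on $\mathfrak a$. It induces a $\nabla$-parallel orthogonal almost complex structure on $M$, and Proposition 2.2 gives 2).

The space $\mathfrak m^{1,0}$ is a subalgebra of $\mathfrak g\otimes\mathbb C$, because the root spaces $P_\alpha^{1,0}$ commute and are normalized by $\mathfrak a$. If $X,Y$ have type $(1,0)$, then $\hat X,\hat Y$ and hence $[\hat X,\hat Y]$ are sections of $(\mathfrak m^{1,0})^R$. Thus $[X,Y]$ has type $(1,0)$, and $J$ is integrable. By [FI, Theorem 10.1], $\nabla$ is the unique hermitian connection with skew-symmetric torsion.

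If $T$ were zero, the operators $X\mapsto R^\nabla(X,Y)Y$ would be symmetric and nilpotent. Then $\nabla$ would be flat, contrary to 2). This proves 1).

*Cohomogeneity.* For $2\le j\le b$ let $u_j(h)\in[-1,1]$ be the cosine of the angle between $\mathbf i$ and $h_j\mathbf ih_j^{-1}$. These functions descend to $M$. Let $Sp(1)$ act on the first factor from the left, $Sp(1)^2$ on the last two factors from the right, and $U(1)\times U(1)$ on each remaining factor from both sides. This action commutes with $K$ and induces isometries of $M$. Its orbits are the level sets of $(u_2,\dots,u_b)$. Hence the cohomogeneity is at most $b-1$.

For the reverse inequality let $b\ge2$. The forms $l_2,\dots,l_s$ are then pairwise independent. By Lemma 3.2, $\mathrm{Iso}_0$ preserves the oriented plane fields defined by $P_\alpha\subset\mathfrak m$ for $\alpha\ge2$ and by $P_j\subset\mathfrak m'$ for $j\le b$. If $x',y'$ and $z,v$ are oriented orthonormal bases of $P_j$ and $P_\alpha$, then (5) gives
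$$R^\nabla(X,Y,Z,V)=-\frac4{\kappa_j}\,l_\alpha\big((1-B)^{-1}\partial_j\big).$$
These functions are $\mathrm{Iso}_0$-invariant, and they determine $B$. Since
$$\langle B\partial_{j-1},\partial_j\rangle=\kappa_j\,v_{j-1,j}\,u_j ,$$
every $u_j$ is invariant. This proves 3).

*Irreducibility.* Suppose that $M=M_1\times M_2$ is a non-trivial Riemannian product. The factors are simply connected, so the harmonic form $T$ is a sum of forms on the factors. Hence $\nabla$ is a product connection, and its holonomy algebra splits as $\mathfrak k=\mathfrak k_1\oplus\mathfrak k_2$. Each weight $l_\alpha$ vanishes on $\mathfrak k_1$ or on $\mathfrak k_2$.

The sum of those $l_\alpha$ that are non-zero on $\mathfrak k_1$ vanishes on both summands, so it is zero. This sum must then contain all of $l_2,\dots,l_s$ or none of them. Thus one factor, say $M_2$, is $\nabla$-flat, and by (2) it is also $\nabla'$-flat. Being compact, simply connected and parallelizable, it has dimension at least 3.

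A vector tangent to $M_2$ is fixed by both holonomy groups. So $x\in\mathfrak a\oplus P_1$ and $x'\in\mathfrak g_{s-1}\oplus\mathfrak g_s$. The first space is the sum of $\mathfrak g_1$ and a line. By (4), the second condition forces the $\mathfrak g_1$-component of $x$ to lie in $\mathbb R\,\mathrm{Ad}_{h_1}\mathbf i$. Hence $\dim M_2\le2$, a contradiction. This proves 4).

*Topology.* Let $b\ge2$. Fix a prime $p$ and choose the $d_j$ so that $p$ divides all $v_{j\alpha}$. Up to homotopy, $M$ is a fibre product of $s$ bundles over $BK$ with fibre $S^3$. Their Euler classes are $\pm(t_\alpha^2-l_\alpha^2)$, where $t_{s-1}=t_s=0$. By the Serre spectral sequence, $H^4(M;\mathbb Z)$ is the group of integral quadratic forms in $t_1,\dots,t_b$ modulo these classes.

Modulo $p$ the relations become $t_1^2,\dots,t_b^2$, so $H^4(M;\mathbb Z)\otimes\mathbb Z_p$ has dimension $\binom b2$. Over $\mathbb Q$ the first $b$ relations are independent and do not contain the monomial $t_{b-1}t_b$, whereas $l_s^2$ does. So $H^4(M;\mathbb Z)$ has rank less than $\binom b2$, and it must have $p$-torsion. Since $p$ is arbitrary, infinitely many homotopy types occur. $\square$

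**Corollary 4.2.** *In every complex dimension $m\ge5$ there are infinitely many compact simply connected non-Kähler Bismut Hermitian–Einstein manifolds with constant soliton potential that are irreducible and not locally homogeneous.*

**Example 4.3.** Without spinors, inhomogeneous solutions occur from dimension 7 on. Take $s=b+1$, $\kappa_\alpha=1$ and $v_j=e_{j+1}$. The quotient is the chain
$$S^3\times_{S^1}S^3\times_{S^1}\dots\times_{S^1}S^3 .$$
The arguments for freeness, triangularity and cohomogeneity apply as before. We obtain a simply connected solution of dimension $2b+3$ and cohomogeneity $b-1$.

## 5. Parallel spinors on solutions with small isometry group

**Theorem 5.1.** *For every $N\ge3$ the manifold $SU(N)\times S^3\times S^3\times S^3$ carries a solution of* (1) *whose isometry group is locally isomorphic to $Sp(1)^5$. If $N\equiv2\pmod4$ is sufficiently large, this solution admits $\nabla$-parallel spinors.*

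**Proof.** Let
$$G=G_1\times G_2\times G_3=Sp(1)^2\times SU(N)\times Sp(1)^3,\qquad K=Sp(1)\times Sp(1).$$
Denote by $\Delta_1,\Delta_3$ the diagonal embeddings of $Sp(1)$ in $G_1,G_3$, and by $\iota:Sp(1)\to SU(N)$ the irreducible representation. Scale the standard metrics of the $G_i$ so that these three maps are isometric. Put
$$l(k_1,k_2)=(1,\iota k_1,\Delta_3k_2),\qquad r(k_1,k_2)=(\Delta_1k_1,\iota k_2,1).$$
The action is free. Setting one component of $h_1$ and one component of $h_3$ equal to 1 gives a global slice, which identifies $M$ with the stated manifold. We have $L=\iota\Delta_1^*+\Delta_3\iota^*$, so Theorem 3.1 applies.

The complement of $\iota(\mathfrak{sp}(1))$ in $\mathfrak{su}(N)$ is $\mathfrak p=V_2\oplus\dots\oplus V_{N-1}$, where $V_j$ is irreducible of dimension $2j+1$. Let $W_1,W_3$ be the complements of the diagonals in $\mathfrak g_1,\mathfrak g_3$. Then
$$\mathfrak m=\mathfrak g_1\oplus\mathfrak p\oplus W_3,\qquad \mathfrak m'=W_1\oplus\mathfrak p\oplus\mathfrak g_3 .$$
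Both spaces generate $\mathfrak g$, so Proposition 2.2 gives the two holonomy groups.

*Isometries.* The $\nabla$-parallel vector fields are the projections of the $x^R$ with $x\in\mathfrak g_1$. The $\nabla'$-parallel ones are the projections of the $y^L$ with $y\in\mathfrak g_3$. By Lemma 3.2, $\mathrm{Iso}_0$ acts on these two Lie algebras by automorphisms. This gives a homomorphism $\mathrm{Iso}_0\to SO(3)^5$. It is onto, since left translations by $G_1$ and right translations by $G_3$ induce isometries. Let $I$ be the identity component of its kernel. We must show that $I$ is trivial.

By (4) and (6), the inner product of the two parallel fields defined by $x$ and $y$ is $\langle\Gamma x,y\rangle$, where
$$\Gamma=\mathrm{Ad}_{h_3}^{-1}\,\Delta_3\,\beta\,\Delta_1^*\,\mathrm{Ad}_{h_1}^{-1},\qquad \beta=\iota^*\mathrm{Ad}_{h_2}^{-1}\,\iota .$$
Thus $\Gamma:M\to\mathrm{Hom}(\mathfrak g_1,\mathfrak g_3)$ is $I$-invariant.

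Let $o\in M$ be the image of the identity, and suppose that $\Gamma([h])=\Gamma(o)=\Delta_3\Delta_1^*$. Then $\beta$ is an isometry, so $\mathrm{Ad}_{h_2}$ preserves $\iota(\mathfrak{sp}(1))$. All automorphisms of $\mathfrak{sp}(1)$ are inner. By Schur's lemma we may therefore move $h$ in its $K$-orbit so that $h_2$ is central.

Comparing the blocks of $\Gamma$ now gives $h_{1,i}h_{3,j}=\pm1$ for all components of $h_1$ and $h_3$. Acting by $(h_{1,1},h_{1,1})\in K$ makes $h$ central in $G$. So the level set of $\Gamma$ through $o$ is finite, and $I$ fixes $o$.

The group $I$ fixes the values at $o$ of all the parallel fields. Hence it acts trivially on $\mathfrak g_1\oplus W_3\subset\mathfrak m=T_oM$. By Lemma 3.2 it preserves each $V_j$.

For $0\neq\xi\in\mathfrak{sp}(1)$ the invariant function $\langle\Gamma\Delta_1\xi,\Delta_3\xi\rangle$ attains its maximum $|\xi|^2$ at $o$. Differentiating along $(1,\exp t\eta,1)$ shows that its Hessian on $\mathfrak p$ is $\eta\mapsto-|[\iota\xi,\eta]|^2$. The null space of this form in $V_j$ is the zero weight line of $\xi$. The connected group $I$ preserves this line and so fixes it pointwise. As $\xi$ varies, these lines span $V_j$. Therefore $I$ acts trivially on $T_oM$, and $I$ is trivial.

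*Spinors.* The second factor of $K$ acts only on $W_3\cong\mathbb R^3\otimes\mathbb C$. It acts through $SO(3)\subset SU(3)$, so it fixes a spinor of $W_3$. The first factor acts only on $\mathfrak p$. It remains to find an $Sp(1)$-fixed vector in the spin module of $\mathfrak p$.

For $1\le\mu\le N-1$, the element $e^{\mathbf i\theta/2}$ rotates $n_\mu=N-\max(\mu,2)$ planes of $\mathfrak p$ through the angle $\mu\theta$. Its character on the spin module is a positive multiple of
$$\chi(\theta)=\prod_{\mu=1}^{N-1}\cos(\mu\theta/2)^{n_\mu}.$$
For $N\equiv2\pmod4$ the number $\sum\mu n_\mu=\frac16(N^3-N)-1$ is even. Then $\chi$ is even and $2\pi$-periodic. By Weyl's integration formula, the multiplicity of the trivial representation is a positive multiple of
$$\int_0^\pi\chi(\theta)\sin^2(\theta/2)\,d\theta .$$

On $[0,\pi/N]$ we have $\chi>0$. On $[0,N^{-2}]$ we have $\chi\ge1-\frac18\theta^2\sum\mu^2n_\mu\ge\frac78$. So $[0,\pi/N]$ contributes at least $CN^{-6}$, with $C>0$ independent of $N$.

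For $\theta\in[\pi/N,\pi]$ put $\mu=\lceil\pi/(2\theta)\rceil$. Then $\mu\le N/2$ and $\mu\theta\in[\pi/2,\pi]$. Since $n_\mu\ge N/2$, this gives $|\chi(\theta)|\le2^{-N/4}$. The integral is therefore positive for large $N$. $\square$

## 6. Cocalibrated $G_2$-structures with vanishing $\nabla$-Ricci tensor

Theorem 4.1 starts in dimension 8. This is the lowest dimension in which quotients of the kind used above carry spinors.

**Proposition 6.1.** *Let $M$ be a triangular quotient with $G$ semisimple and $\dim K>0$, such that $\mathfrak m$ and $\mathfrak m'$ each generate $\mathfrak g$. If there is a $\nabla$-parallel spinor, then $\dim M\ge8$.*

**Proof.** The holonomy algebra $\mathfrak k$ acts faithfully on $\mathfrak m$. Since $l(\mathfrak k)=L(\mathfrak g)\subset\mathfrak g_2\oplus\dots\oplus\mathfrak g_s$, it acts trivially on $\mathfrak g_1\subset\mathfrak m$, which has dimension at least 3. Suppose that $\dim M\le7$. The complement of $\mathfrak g_1$ in $\mathfrak m$ then has dimension at most 4. A fixed spinor forces this dimension to be 4 and $\mathfrak k\subset\mathfrak{su}(2)$. So $\mathfrak g_2\oplus\dots\oplus\mathfrak g_s$ is semisimple of dimension 5 or 7, which is impossible. $\square$

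In dimension 7 we use a different construction. By [FI, Theorems 4.8 and 5.4], a cocalibrated $G_2$-structure $\omega^3$ has characteristic torsion
$$T=\tfrac16(d\omega^3,*\omega^3)\,\omega^3-*d\omega^3,$$
and $\mathrm{Ric}^\nabla=0$ holds exactly when $T$ is closed and coclosed.

Let $\nu$ be the standard volume form of $\mathbb R^4$. On $E=\Lambda^2(\mathbb R^4)^*$ define an inner product of signature $(3,3)$ by $\eta\wedge\eta'=2\langle\eta,\eta'\rangle\nu$. Each positive 3-plane in $E$ is the space $\Lambda^+$ of a unique metric on $\mathbb R^4$ with volume form $\nu$.

Let $a$ be an $E$-valued 1-form on a connected oriented 3-manifold $U$ such that $\langle a,a\rangle$ is a Riemannian metric. Denote its Hodge operator by $*_U$. We regard $a$ as a 3-form on $U\times\mathbb R^4$. After replacing $a$ by $-a$ if necessary,
$$\omega^3=\mathrm{vol}_U+a$$
is a $G_2$-structure with $*\omega^3=\nu+*_Ua$. Its metric is the sum of $\langle a,a\rangle$ and the fibre metric $\gamma$ determined by $\Lambda^+=a(TU)$. This is the semi-flat ansatz of [Ba], where the case $c=0$ of the next lemma is studied.

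**Lemma 6.2.** *Suppose that $da=c\,{*_U}a$ for a constant $c$, and that $d\,{*_U}a=0$. Then $\omega^3$ is cocalibrated, $T=c\,\mathrm{vol}_U$ and $\mathrm{Ric}^\nabla=0$.*

**Proof.** We have $d*\omega^3=0$ and $d\omega^3=c\,{*_U}a$. Hence $(d\omega^3,*\omega^3)=6c$ and $*d\omega^3=c\,a$, which gives $T=c\,\mathrm{vol}_U$. Both $T$ and $*T=c\,\nu$ are closed. $\square$

**Theorem 6.3.** *There is a cocalibrated $G_2$-structure on $\mathbb R^7$ with $T\ne0$ and $\mathrm{Ric}^\nabla=0$ whose characteristic connection has holonomy group $G_2$.*

**Proof.** *Reduction to ordinary differential equations.* Let $A_1,A_2\in\mathfrak{so}(E)$ commute. On $U=\mathbb R^2\times(-\varepsilon,\varepsilon)$ put
$$a=e^{xA_1+yA_2}\big(p(t)\,dx+q(t)\,dy+n(t)\,dt\big),$$
where $p,q$ span a positive plane. Let $p^*,q^*$ be the dual basis of this plane, and let $w>0$ be given by $w^2=\langle p,p\rangle\langle q,q\rangle-\langle p,q\rangle^2$. If
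$$\langle n,p\rangle=\langle n,q\rangle=0,\qquad \langle n,n\rangle=1, \tag{8}$$
then
$$*_Ua=w\,e^{xA_1+yA_2}(p^*dy\wedge dt+q^*dt\wedge dx+n\,dx\wedge dy).$$
The equations of Lemma 6.2 become the system
$$\dot p=A_1n+cwq^*,\qquad \dot q=A_2n-cwp^*,\qquad \tfrac d{dt}(wn)=-w(A_1p^*+A_2q^*), \tag{9}$$
together with the constraint
$$A_1q-A_2p=c\,wn. \tag{10}$$

We check that (9) preserves (10) and (8). The derivative of $A_1q-A_2p-cwn$ is $[A_1,A_2]n=0$, so (10) is preserved. Since $A_i$ is skew-adjoint, $\langle p^*,A_ip\rangle+\langle q^*,A_iq\rangle=0$. Using this and (10), we get
$$\tfrac d{dt}\langle wn,p\rangle=w\,\langle q^*,A_2p-A_1q+cwn\rangle=0,$$
$$\tfrac d{dt}\langle wn,q\rangle=w\,\langle p^*,A_1q-A_2p-cwn\rangle=0 .$$
Finally,
$$\tfrac d{dt}\langle wn,wn\rangle=2w^2\big(\langle p^*,A_1n\rangle+\langle q^*,A_2n\rangle\big)=\tfrac d{dt}w^2 .$$

*Initial values.* Choose an orthonormal basis of $E$ with $e_1,e_2,e_3$ positive and $f_1,f_2,f_3$ negative. Let $b_i\in\mathfrak{so}(E)$ interchange $e_i$ and $f_i$ and annihilate the other basis vectors. Put
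$$A_1=b_1+b_3,\qquad A_2=b_2,$$
$$p(0)=e_1,\qquad q(0)=\sqrt{1+c^2}\,e_2+c\,f_3,\qquad n(0)=e_3 .$$
Then (8) and (10) hold at $t=0$. For small $\varepsilon$ and small $|c|$ we obtain $G_2$-structures $\omega^3_c$ on $U\times\mathbb R^4\cong\mathbb R^7$. They depend smoothly on $c$, and Lemma 6.2 applies to them.

*Holonomy for $c=0$.* The structure $\omega^3_0$ is torsion-free. A simply connected torsion-free $G_2$-manifold has holonomy $G_2$ unless it has a non-zero parallel vector field [Br].

For $X\in TU$ let $S_X=\frac12\gamma^{-1}\partial_X\gamma$. For constant fields $v,v'$ on $\mathbb R^4$ we have
$$\nabla^g_Xv=S_Xv,\qquad g(\nabla^g_vv',X)=-\gamma(S_Xv,v'). \tag{11}$$
Under the isomorphism $S^2_0(\mathbb R^4)\cong\mathrm{Hom}(\Lambda^+,\Lambda^-)$, the endomorphism $S_X$ corresponds, up to a fixed non-zero factor, to the derivative of the plane $a(TU)$ in the direction $X$. At the origin, the derivatives in the directions $\partial_x,\partial_y,\partial_t$ send $(e_1,e_2,e_3)$ to
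$$(f_1,0,f_3),\qquad (0,f_2,0),\qquad (f_3,0,-f_1-f_2).$$
These three maps are independent, so $X\mapsto S_X$ is injective there. The second has rank one. Hence $S_{\partial_y}$ is a non-zero multiple of a product of two complex structures, and it is invertible.

Suppose that the space $\mathcal P$ of parallel vector fields is non-zero. It is closed under the cross product. The cross product with a unit element $Z$ is a complex structure on $Z^\perp\cap\mathcal P$, so $\dim\mathcal P$ is odd. The translations of $\mathbb R^4$ form a connected abelian group acting orthogonally on $\mathcal P$. They therefore fix some $Z\ne0$.

Applying the isometry $-\mathrm{Id}$ of $\mathbb R^4$ shows that the horizontal part $X$ and the vertical part $V$ of $Z$ are separately parallel and translation invariant. Thus $\nabla^g_Xv=\nabla^g_Vv=0$ for every constant field $v$. By (11), $S_X=0$ and $S_{\partial_y}V=0$ at the origin. So $Z=0$, a contradiction. Hence $\omega_0^3$ has holonomy $G_2$.

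*Holonomy for $c\neq0$.* By the Ambrose–Singer theorem, for $c=0$ there are fourteen curvature endomorphisms that become independent after parallel transport to the origin along suitable paths. The same paths and tangent vectors give independent endomorphisms for the characteristic connection of $\omega^3_c$ when $|c|$ is small. Its holonomy group lies in $G_2$ and has dimension 14, so it equals $G_2$. Its torsion $c\,\mathrm{vol}_U$ is non-zero for $c\neq0$. $\square$
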